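\documentclass[10pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\ep}{\varepsilon}
\newcommand{\1}{\mathbf 1}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\begin{document}

\title{Sharp depinning and homogenization of a planar curvature flow with Poisson obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A curve moves in the plane by its curvature and by a constant force $F$, through a Poisson field of obstacles. We prove that its depinning transition is sharp. Below a critical force $F_c$ every front stops within a logarithmic distance. For every $F>F_c$ it travels with a positive deterministic speed, and the level set equation homogenizes outside a family of small holes. The obstacles need not be weak or sparse. The existence of the speed comes from a concentration inequality and an almost subadditive inequality. These rest on a lower bound for the velocity which holds all the way down to $F_c$.
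\end{abstract}

\paragraph{AMS Classification:} 35B27, 35D40, 53E10, 60K35.

\paragraph{Keywords:} forced mean curvature flow, depinning, stochastic homogenization.

\tableofcontents

\section*{Introduction}

This paper is about the large scale motion of a curve which is pushed by a constant force $F$, smoothed by its line tension and held back by randomly placed obstacles. The standard example is a dislocation gliding in a plane which contains impurities \cite{FM}. Two thresholds are attached to such a model: the force $F_*$ up to which the curve stays pinned, and the force $F^*$ beyond which it advances linearly in time. One would like to know whether $F_*=F^*$, and whether the moving curve obeys a deterministic macroscopic law. We answer both questions for Poisson obstacles in the plane.

Let us recall what is known. In periodic media, forced mean curvature flow homogenizes under a strong coercivity condition \cite{LS} and, in the plane, for every positive forcing \cite{CM}. The depinning transition of a periodic semilinear model is analysed in \cite{DY}. In random media, Armstrong and Cardaliaguet \cite{AC} prove homogenization under the coercivity condition, and Feldman \cite{Fe} treats a positive forcing in the plane. In these two works no obstacle can stop the front. At the other end, Dirr, Dondl and Scheutzow \cite{DDS} prove pinning for small forces. Whether a sub-ballistic phase lies in between is asked, for lattice models, in \cite{BT}; see also \cite{DS}. The closest results are those of Fischer and Ingmanns. In \cite{FI1} they obtain quantitative homogenization with obstacles that may block the front locally but are sufficiently sparse, which keeps the model away from the transition. In \cite{FI2} they give a sufficient criterion for ballistic motion and review the literature on $F_*$ and $F^*$. As far as we know, neither the equality $F_*=F^*$ nor homogenization in the whole depinned phase had been obtained for the curvature flow with random obstacles.

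\paragraph*{Short description of the model.} The invaded region moves with outward normal velocity
\[
V=-\kappa+F-f(x),
\]
where $\kappa$ is the curvature of its boundary. The function $f\ge0$ is made of radial bumps with random bounded strengths, centred at the points of a Poisson process.

\paragraph*{The result and the limit model.} Theorem \ref{thm.main} provides a critical force $F_c>0$. If $F<F_c$, the front never moves forward by more than a logarithmic distance. If $F>F_c$, the rescaled front converges almost surely to the motion $V=c(F)$, where $c(F)>0$. Thus $F_*=F^*=F_c$. The proof uses the topology of the plane and the symmetries of the Poisson process. It does not cover higher dimensions or the single value $F=F_c$, and in contrast with \cite{FI1} we give no rate for the homogenization.

\paragraph*{Method of proof.} We follow the scheme by which Cardaliaguet and Forcadel \cite{CF} construct the flux limiter of a random traffic model. It starts from a lower bound on the velocity. This bound converts a displacement into a delay, so that a martingale argument, in the line of \cite{Ke93,AC}, yields a concentration inequality. Restarting the solution by comparison gives an almost additive inequality, and hence a limit. An approximate finite speed of propagation then extends the result to general data.

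Here the first and the last ingredients are not available, since the front stalls, leaves holes behind, and can close thin gaps arbitrarily fast. To bound the velocity from below, we show that a front which stalls on a large scale contains a stationary piece that is concave or nearly flat. We call such a piece a cup. The Poisson process is invariant under area preserving maps, so a cup can be bent at the price of a small change of $F$. This is a geometric version of the statistical tilt symmetry used in physics. If cups have a probability bounded below, a sharp threshold argument borrowed from \cite{FK,BR} makes them very likely at a slightly smaller force. We can then assemble them into closed barriers, and that force is at most $F_c$. Therefore cups are rare above $F_c$, and the front crosses most boxes in bounded time.

For the speed of propagation we use a sup-convolution with a logarithmic penalization whose scale depends on the position. It is related to the doubling argument of \cite{AC} and to the convolutions with variable radius of \cite{Ca}. It allows us to cut off a subsolution by any slowly varying function which is constant where the front is very slow.

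\subsection*{Organization of the paper}

Section 1 contains the assumptions and the statement. Section 2 is deterministic and deals with arrival times. The lower bound on the velocity is proved in Section 3, and the speed is constructed in Section 4. Section 5 completes the proof. Three auxiliary estimates are in the appendix. Constants $C$ are deterministic, may vary from one line to the next, and never depend on the large parameters $R$, $n$, $1/\ep$.

\section{The main result}

\subsection{Statement of the problem}

Let $F>0$, $g=F-f$ and $\Delta_1u=|Du|\,{\rm div}(Du/|Du|)$. For $u_0$ bounded and uniformly continuous, let $u^\ep$ be the viscosity solution of
\begin{equation}\label{eq.flow}
\partial_tu^\ep=\ep\Delta_1u^\ep+g(x/\ep)|Du^\ep|\quad\text{in }\R^2\times(0,\infty),\qquad u^\ep(\cdot,0)=u_0 .
\end{equation}
We write $u$ for the solution with $\ep=1$. The general case reduces to this one by the change of variables $(x,t)\mapsto(x/\ep,t/\ep)$. We use the following standard facts \cite{BSS,CIL,Gi}, valid for $g$ bounded and Lipschitz. The problem is well posed and satisfies the comparison principle. A continuous nondecreasing function of a supersolution is a supersolution, and so is $\1_{\{u>a\}}$. The set $\{u(\cdot,t)>a\}$ depends on $u_0$ only through $\{u_0>a\}$.

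\medskip
\noindent{\bf Notation:} $B(x,r)$ and $\bar B(x,r)$ are the open and closed discs. A \emph{continuum} is a nonempty compact connected set. We set $a\wedge b=\min\{a,b\}$ and $a_+=\max\{a,0\}$.

\subsection{Assumptions}

\begin{itemize}
\item[$(H_1)$] The centres $(x_i)$ of the obstacles form a Poisson process of intensity $\lambda>0$ in $\R^2$. They carry i.i.d.\ marks $s_i\in[0,1]$, which are not almost surely $0$. The marked process is denoted by $\Pi$.
\item[$(H_2)$] The profile $b:[0,\infty)\to[0,\infty)$ is Lipschitz, vanishes on $[1,\infty)$ and satisfies $b(0)>0$. We set
\[
f(x)=\max_i\ s_i\,b(|x-x_i|).
\]
\end{itemize}
Taking the maximum keeps $f$ bounded and Lipschitz where obstacles overlap. There is no restriction on $\lambda$ or on the size of $b$, and the obstacles may be identical.

\subsection{The critical force}

A closed set $D$ is \emph{pinned} in an open set $\Omega$, for the force $F$, if
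\begin{equation}\label{eq.pinned}
\Delta_1\phi(x)\ge g(x)|D\phi(x)|
\end{equation}
whenever $\phi\in C^2$, the restriction $\phi|_D$ has a local minimum at $x\in D\cap\Omega$, and $D\phi(x)\ne0$. For a smooth set this says that the curvature of $\partial D$, counted positively for a disc, is at most $f-F$. The front cannot enter such a set. The property persists if $F$ is decreased or obstacles are added. We note that
\begin{equation}\label{eq.union}
\begin{array}{c}
\text{a closed set is pinned in $\R^2$ if each of its boundary points}\\
\text{belongs to a closed subset which is pinned near that point.}
\end{array}
\end{equation}

We also need two elementary facts on percolation; see \cite{Ke82}. Suppose that the sites of a square lattice are declared good or bad. A \emph{cluster} is a component of the bad sites for $*$-adjacency, in which diagonal neighbours are adjacent. A \emph{circuit} is a simple closed nearest neighbour polygon. Let $C_0$ be such that a site belongs to at most $C_0^k$ $*$-connected sets of size $k$.
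\begin{itemize}
\item[$(P_1)$] There is a universal $q_0>0$ with the following property. Assume that each site is bad with probability at most $q_0$, and that sites more than $30$ lattice units apart from one another are mutually independent. Then a finite set $S$ is entirely bad with probability at most $(e^2C_0)^{-|S|}$. In particular a given site is in a cluster of size at least $k$ with probability at most $e^{-2k}$, and it starts an infinite nearest neighbour path of good sites with positive probability.
\item[$(P_2)$] If all clusters meeting a $5\times5$ block have size at most $k$, then the central $3\times3$ block is surrounded by a circuit of at most $C(1+k)$ good sites.
\end{itemize}
For $(P_2)$, take the outer boundary of the union of the small block and these clusters.

Let $I_r(F)$ be the event that some compact set $D$, pinned in $\R^2$, satisfies $\bar B(0,r)\subset D\subset\bar B(0,4r)$. We define
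\begin{equation}\label{eq.Fc}
F_c=\sup\{F>0:\ \P[I_r(F)]>1-q_0\text{ for some }r\ge1\}.
\end{equation}
Lemma \ref{lem.positive} shows that $0<F_c\le\|b\|_\infty$.

\subsection{The main result}

\begin{Theorem}\label{thm.main}
Assume $(H_1)$ and $(H_2)$.

(i) If $0<F<F_c$, there are a constant $C$ and an almost surely finite random variable $Y$ such that, for all $u_0$, $x$ and $t\ge0$,
\[
u(x,t)\le\max\{u_0(y):\ |y-x|\le Y+C\log(1+|x|)\}.
\]

(ii) If $F>F_c$, there is a deterministic $c=c(F)\in(0,\infty)$ such that the following holds almost surely, for all $u_0$. Let
\[
\bar u(x,t)=\max_{|y-x|\le ct}u_0(y)
\]
be the solution of $\partial_t\bar u=c|D\bar u|$ with initial datum $u_0$. Then:
\begin{itemize}
\item[(a)] $(u^\ep-\bar u)_+\to0$ locally uniformly in $\R^2\times[0,\infty)$;
\item[(b)] for all $t,\eta,r>0$, the supremum of the diameters of the connected components of
\[
\{x\in\bar B(0,r):\ u^\ep(x,t)\le\bar u(x,t)-\eta\}
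\]
tends to $0$ as $\ep\to0$.
\end{itemize}
\end{Theorem}

The holes in (b) cannot be avoided in general, because a single strong obstacle contains a pinned disc. Taking $u_0(x)=-\arctan x_2$ gives the sharpness of the transition in its usual form.

\begin{Corollary}
Let $\mathcal O_t$ be the evolution of the half-plane $\{x_2<0\}$. If $F<F_c$, then almost surely
\[
\mathcal O_t\subset\{x_2\le Y+C\log(1+|x|)\}\qquad\text{for all }t.
\]
If $F>F_c$, then almost surely $t^{-1}\mathcal O_t$ converges to $\{x_2\le c(F)\}$, locally in the Hausdorff sense, as $t\to\infty$.
\end{Corollary}

\section{Properties of the arrival times}

In this section $g$ is any bounded Lipschitz function with $g\le F$.

\subsection{Basic properties}

The time $m(x)$ at which an advancing front reaches $x$ formally solves $-\Delta_1m+g|Dm|=1$. A real valued upper semicontinuous function $m$ is called a \emph{subsolution} if, whenever $\phi\in C^2$ and $m-\phi$ has a local maximum at $x$, there is a unit vector $\xi\perp D\phi(x)$ such that
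\begin{equation}\label{eq.sub}
-\xi\cdot D^2\phi(x)\xi+g(x)|D\phi(x)|\le1 .
\end{equation}
This is the usual viscosity definition. A function with values in $[0,\infty]$ is a subsolution if all its truncations $m\wedge t$ are.

The notion is local. It is preserved by adding a constant, by multiplication by $a\in[0,1]$, by truncation, and by taking the upper semicontinuous envelope of a supremum. It passes to upper half-relaxed limits, also when $g$ converges locally uniformly, and in particular to decreasing limits. For the truncation, compose $m$ with smooth functions whose derivative lies in $(0,1]$ and pass to the limit.

\begin{Lemma}\label{lem.indicator}
If $D$ is closed and $\1_D$ is a subsolution in $\Omega$, then $D$ is pinned in $\Omega$. If $D$ is pinned in $\Omega$, then $M\1_D$ is a subsolution in $\Omega$ for every $M>0$.
\end{Lemma}

\begin{proof}
If $\phi|_D$ has a local minimum at $x$, then $\1_D-k\phi$ has a local maximum at $x$ for every $k>0$. Letting $k\to\infty$ in \eqref{eq.sub} gives \eqref{eq.pinned}.

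Conversely, let $M\1_D-\phi$ have a local maximum at $x\in D\cap\Omega$, so that $\phi|_D$ has a local minimum there. If $D\phi(x)\neq0$, we use \eqref{eq.pinned}. If $D\phi(x)=0$, we note that \eqref{eq.pinned} excludes isolated points of $D$. Hence $D^2\phi(x)$ has a nonnegative eigenvalue, and \eqref{eq.sub} holds.
\end{proof}

For a nonempty open set $O$, let $m_O:\R^2\to[0,\infty]$ be the largest subsolution vanishing on $O$. It is nonincreasing in $O$. We set $A_0=O$ and, for $t>0$, we let $A_t$ be the open set $\{m_O<t\}$.

\begin{Lemma}\label{lem.basic}
(a) $m_O(x)\ge(\dist(x,O)-1)/(F+2)$.

(b) $m_{A_t}=(m_O-t)_+$.

(c) If $O$ is connected, so is $A_t$.

(d) The function $m_O$ does not depend on the values of $g$ in $O$. The function $m_O\wedge t$ is unchanged if $g$ is modified outside a neighbourhood of $\overline{A_t}$.
\end{Lemma}

\begin{proof}
(a) The function $y\mapsto-|y-x|/(F+2)$ is a classical subsolution for $|y-x|>1/2$. So $(\dist(x,O)-\max\{|y-x|,1\})_+/(F+2)$ is a subsolution, and it vanishes on $O$.

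(b) Let $t>0$. The subsolution $(m_O-t)_+$ vanishes on $A_t$, which gives one inequality. For the other, let $m'=m_{A_t}\wedge s$ and $w=m_O\wedge t+m'$, and let $\phi$ touch $w$ from above at $x$. If $m'(x)=0$, then $\phi$ touches $m_O\wedge t$ from above. If $m'(x)>0$, then $\phi-t$ touches $m'$ from above, because $\phi>t$ near $x$ and $w=t+m'$ wherever $m'>0$. Thus $w$ is a subsolution, and $w\le m_O$. We let $s\to\infty$.

(c) Suppose that a component $A'$ of $A_t$ misses $O$. As $m_O\ge t$ on $\partial A'$, replacing $m_O$ by $t$ in $A'$ gives an upper semicontinuous function. It is a subsolution: it is constant in $A'$, and at any other point its test functions are test functions for $m_O$. This contradicts maximality.

(d) The first claim holds because constants are subsolutions for every $g$. For the same reason $m_O\wedge t$ is a subsolution for the modified forcing $g'$. So $m'_O\ge m_O\wedge t$ and $A'_t\subset A_t$. We may then exchange $g$ and $g'$.
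\end{proof}

\subsection{Filling the holes}

Let $m\ge0$ be a subsolution in $\R^2$. A \emph{$t$-pocket} is a bounded open set $G$ such that $m<t$ on $\partial G$. A finite union of $t$-pockets is a $t$-pocket. A connected subset of $\{m\ge t\}$ which meets a $t$-pocket is contained in it. Let $m^{G,t}$ be equal to $m\wedge t$ in $G$ and to $m$ elsewhere.

\begin{Lemma}\label{lem.pocket}
The infimum of any family of functions $m^{G,t}$ is a subsolution.
\end{Lemma}

\begin{proof}
Near any point, a finite minimum of such functions coincides with $m\wedge t$ for some $t\in(0,\infty]$. So it is a subsolution. An infimum of upper semicontinuous functions on $\R^2$ is the infimum of a countable subfamily, hence a decreasing limit of finite minima.
\end{proof}

Our main quantity is the \emph{time function}
\[
T(O,x)=\inf\{t>0:\ x\text{ lies in a $t$-pocket of }m_O\}.
\]
It is at most $m_O(x)$ and is nonincreasing in $O$. By Lemma \ref{lem.pocket}, $T(O,\cdot)$ is a subsolution. Lemma \ref{lem.basic}(b) gives
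\begin{equation}\label{eq.dp}
T(A_t,\cdot)=(T(O,\cdot)-t)_+ .
\end{equation}

\begin{Lemma}\label{lem.restart}
If $O'$ is open and bounded and $T(O,\cdot)<t$ on $\overline{O'}$, then $T(O,\cdot)\le t+T(O',\cdot)$.
\end{Lemma}

\begin{proof}
By compactness $\overline{O'}$ lies in a $t$-pocket $G$ of $m_O$. The subsolution $(m_O^{G,t}-t)_+$ vanishes on $O'$, so $m_O\le t+m_{O'}$ outside $G$. If $G'$ is an $s$-pocket of $m_{O'}$, it follows that $G\cup G'$ is a $(t+s)$-pocket of $m_O$.
\end{proof}

By stability, $m_O(x)$ and $T(O,x)$ are upper semicontinuous functions of $g$ for local uniform convergence. Likewise, the events which assert the existence of a pinned set or of a subsolution under closed constraints are closed sets of forcings. This settles the questions of measurability below.

\subsection{Approximate speed of propagation}

The next lemma subtracts a slowly varying function $\sigma$ from a subsolution. Where the subsolution oscillates strongly, $\sigma$ has to be very flat.

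\begin{Lemma}\label{lem.cutoff}
There is $C_*$, depending only on $\|g\|_\infty$ and on the Lipschitz constant of $g$, with the following property. Let $0<\beta<1/C_*$ and $a=1-C_*\beta$. Let $v$ be a bounded subsolution in $\R^2$, and let $\omega\ge0$ and $\sigma$ be smooth. Assume that, in an open set $\Omega$,
\[
|D\omega|\le 1,\qquad|D^2\omega|\le1,\qquad|D\sigma|\le\beta e^{-2\omega},\qquad|D^2\sigma|\le\beta,
\]
and that $v(y)-v(x)\le4\beta\omega(x)$ for $x\in\Omega$ and $|y-x|\le1$. Then there is a subsolution $w$ in $\Omega$ such that
\[
av-\sigma\le w\le av-\sigma+4\beta\omega .
\]
\end{Lemma}

\begin{proof}
Set $Z(x,y)=e^{\omega(x)}(y-x)$, $\psi(z)=\beta\log(1+|z|^4)$ and
\[
\Psi(x,y)=\sigma(x)+\psi(Z(x,y)),\qquad w(x)=\max_{|y-x|\le1}\{av(y)-\Psi(x,y)\}.
\]
The function $w$ is upper semicontinuous and satisfies the stated bounds. For $|y-x|=1$ we have $\psi(Z)>4\beta\omega(x)$, so the maximum is attained only at points with $|y-x|<1$.

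Let $\phi$ touch $w$ from above at $x_0\in\Omega$, and let $y_0$ be a corresponding maximum point. Then
\begin{equation}\label{eq.touch}
av(y)\le\phi(x)+\Psi(x,y)\quad\text{near }(x_0,y_0),\quad\text{with equality at }(x_0,y_0).
\end{equation}
From now on everything is evaluated at $(x_0,y_0)$. Put
\[
r=|y_0-x_0|<1,\qquad k=\frac{|Z|^4}{1+|Z|^4},\qquad p=D\phi,\qquad q=D_y\Psi .
\]
Taking $y=y_0$ in \eqref{eq.touch} gives $p=-D_x\Psi$ and $D^2\phi\ge-D^2_x\Psi$. If $r=0$, this yields $|p|\le\beta$ and $D^2\phi\ge-\beta I$, and \eqref{eq.sub} follows. Assume $r>0$. Then $p=q-D\sigma-4\beta kD\omega$, and
\begin{equation}\label{eq.pq}
|q|=4\beta k/r,\qquad|p-q|\le|D\sigma|+r|q|\le5\beta .
\end{equation}
We have $|D\psi|=4\beta k/|Z|$ and $|D^2\psi|\le C\beta k/|Z|^2$. In a direction $(\xi',\xi)$ with $|\xi'|=1$, the first and second derivatives of $Z$ are bounded by $2|Z|(1+|\xi-\xi'|/r)$. Therefore
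\begin{equation}\label{eq.hess}
(\xi',\xi)\cdot D^2\Psi\,(\xi',\xi)\le\beta+C\beta k\,(1+|\xi-\xi'|/r)^2 .
\end{equation}

Suppose first that $k\le r^2$. Then $|p|\le C\beta$, and \eqref{eq.hess} with $\xi=0$ gives $D^2\phi\ge-C\beta I$. So \eqref{eq.sub} holds.

Suppose now that $k>r^2$. Since $k\le e^{4\omega}r^4$, we get $\sqrt k>e^{-2\omega}\ge|D\sigma|/\beta$. Let $Q$ be the rotation which maps $q/|q|$ to $p/|p|$, with $Q=I$ if $p=0$. Substituting $x=x_0+Q(y-y_0)$ in \eqref{eq.touch} produces a test function for $av$ at $y_0$, with gradient $q$. Let $\xi\perp q$ be a unit vector and let $\xi'=Q\xi$, so that $\xi'\perp p$. We obtain
\[
-\xi'\cdot D^2\phi\,\xi'-(\xi',\xi)\cdot D^2\Psi\,(\xi',\xi)+g(y_0)|q|\le a .
\]
By \eqref{eq.pq},
\[
\frac{|\xi-\xi'|}{r}\le\frac{2|p-q|}{r|q|}\le2+\frac{|D\sigma|}{2\beta k}\le2+\frac1{2\sqrt k},
\]
so the right-hand side of \eqref{eq.hess} is at most $C\beta$. Moreover
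\[
g(x_0)|p|-g(y_0)|q|\le Cr|q|+C|p-q|\le C\beta .
\]
Hence $-\xi'\cdot D^2\phi\,\xi'+g(x_0)|p|\le a+C\beta\le1$ if $C_*$ is large enough.
\end{proof}

\section{A lower bound on the velocity}

Unless otherwise stated, $F>F_c$ is now fixed. The aim of this section is to show that, on a large but fixed scale, the front crosses most boxes in bounded time.

\subsection{Deformation of the medium}

\begin{Lemma}\label{lem.deform}
Let $\delta$ be small. Let $\Phi$ be a $C^2$ diffeomorphism of $\R^2$ such that $|D\Phi-Q|\le\delta$ for a fixed rotation $Q$, and $|D^2\Phi|\le\delta$. Suppose that $D$ is pinned in $\Omega$ for the obstacles $\Pi$ and a force $F'\in(0,F]$. Then $\Phi(D)$ is pinned in $\Phi(\Omega)$ for the obstacles $\Phi(\Pi)$ and the force $F'-C\delta$, where $C$ depends only on $F$ and $b$.
\end{Lemma}

Here $\Phi$ moves the centres and leaves the marks unchanged. If $\det D\Phi$ is constant, $\Phi(\Pi)$ is a Poisson process of intensity $\lambda/\det D\Phi$.

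\begin{proof}
Let $\phi$ be a test function for $\Phi(D)$ at $\Phi(x)$. Let $\kappa'=\Delta_1\phi/|D\phi|$ be the curvature of its level curve at that point, and let $\kappa$ be the same quantity for $\phi\circ\Phi$ at $x$. If $\xi$ is the unit tangent to the latter curve, then
\[
\kappa'=\kappa\,\frac{\det D\Phi}{|D\Phi\,\xi|^3}+O(\delta)\ge\kappa-C\delta(1+|\kappa|).
\]
The last expression is increasing in $\kappa$, and $\kappa\ge F'-f(x)$ by \eqref{eq.pinned}. So $\kappa'\ge F'-f(x)-C\delta$. Finally, $\Phi$ multiplies distances by a factor in $[1-\delta,1+\delta]$. By $(H_2)$, the field $f'$ generated by $\Phi(\Pi)$ therefore satisfies $|f'(\Phi(x))-f(x)|\le C\delta$.
\end{proof}

\subsection{Cups are rare}

For $\delta,\alpha>0$, let $\mathcal X(\delta,\alpha)$ be the set of triples $(\Omega,B,K)$ such that:
\begin{itemize}
\item $\Omega$ is an open disc, of some radius $\rho$;
\item $B\subset\bar B(0,10)$ is a closed disc of radius $\delta\rho$ which meets $\partial\Omega$;
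\item $K\subset B$ is a continuum with $\alpha\le\diam K\le2\alpha$ and $\dist(K,\R^2\setminus\Omega)\ge20\alpha$.
\end{itemize}
This set is compact for the Hausdorff distance. A \emph{cup of size $R$} is a compact set $D$ such that, for one of these triples, $RK\subset D\subset RB$ and $D$ is pinned in $R\Omega$. Nothing is required of the \emph{mouth} $D\setminus R\Omega$.

\begin{Theorem}\label{thm.cups}
If $\delta>0$ is small enough, depending on $F$, then for every $\alpha>0$ the probability that there is a cup of size $R$ tends to $0$ as $R\to\infty$.
\end{Theorem}

\begin{proof}
Suppose that the conclusion fails for some $\delta$ and $\alpha$. We show that $F-C\delta\le F_c$, where $C$ depends only on $F$ and $b$. This is a contradiction for small $\delta$.

\emph{Step 1: a cup with a prescribed shape.} Given a triple and $\alpha'>0$, let $B^{\alpha'}$ be the disc $B$ with its radius increased by $\alpha'$, and let $\Omega^{-\alpha'}$ be $\Omega$ with its radius decreased by $\alpha'$. Let $E_R(F,\alpha')$ be the event that some compact set $D\subset RB^{\alpha'}$ is pinned in $R\Omega^{-\alpha'}$ and contains a continuum within Hausdorff distance $\alpha'R$ of $RK$. Any cup whose triple is close enough to the given one realizes this event. By compactness, there is thus one triple, fixed from now on, such that
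\[
\limsup_{R\to\infty}\P[E_R(F,\alpha')]>0\qquad\text{for every small }\alpha'>0 .
\]
Let $\P'$ be the law with intensity $(1+\delta)\lambda$. Lemma \ref{lem.threshold} gives, for every small $\alpha'>0$,
\begin{equation}\label{eq.likely}
\limsup_{R\to\infty}\P'[E_R(F-\delta,2\alpha')]=1 .
\end{equation}

\emph{Step 2: straightening the mouth.} We use coordinates centred at a point of $B\cap\partial\Omega$, with $e_2$ the outward normal to $\Omega$. Let $\chi$ be smooth, with $|\chi'|\le4\delta$ and $\chi''$ bounded, and such that $\chi(s)=\rho-\sqrt{\rho^2-s^2}$ for $|s|\le3\delta\rho$. The shear
\[
S(y)=(y_1,\,y_2+\chi(y_1))
\]
preserves area. In the disc $W=\bar B(0,3\delta\rho)$, the set $\Omega$ is given by $y_2+\chi(y_1)<0$. So $K'=S(K)$ lies in $\{y_2\le-20\alpha\}$, and $0<\diam K'\le3\alpha$. For small $\alpha'$ we have $B^{2\alpha'}\subset W$ and
\begin{equation}\label{eq.mouth}
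S(B^{2\alpha'}\setminus\Omega^{-2\alpha'})\subset S(W)\cap\{y_2\ge-\alpha\}.
\end{equation}

\emph{Step 3: two copies which must cross.} Take two orthogonal axes at $45$ degrees to a chord of $K'$. The smallest rectangle containing $K'$ with sides parallel to these axes is nondegenerate. Let $z$ be its centre. Then $K'\subset\bar B(z,3\alpha)$ and $z_2\le-17\alpha$.

Let $\mathsf A$ be the affine map which fixes $z$ and multiplies lengths by $1+\gamma$ along the first axis and by $(1+\gamma)^{-1}$ along the second. We choose $\gamma\in(0,\delta)$ so small that $\mathsf A$ moves the points of $S(W)$ by at most $\alpha$. The set $\mathsf AK'$ extends strictly beyond $K'$ on both sides along the first axis, and the reverse is true along the second. Two continua which cross a rectangle in the two different directions must meet. Hence there is $\alpha''\in(0,\alpha)$ such that
\begin{equation}\label{eq.cross}
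\begin{array}{c}
\text{any two continua within Hausdorff distance $2\alpha''$}\\
\text{of $K'$ and of $\mathsf AK'$, respectively, intersect.}
\end{array}
\end{equation}

\emph{Step 4: a ring of cups.} Let $o=z+\Lambda e_2$. The right-hand side of \eqref{eq.mouth} and its image under $\mathsf A$ are bounded sets, at least $15\alpha$ higher than $z$. We fix $\Lambda\ge20\alpha$ so large that both lie in $B(o,\Lambda-10\alpha)$, and that $S(W)\cup\mathsf AS(W)\subset B(o,2\Lambda)$.

Let $\Theta$ be the rotation of centre $o$ and angle $2\pi/J$. We take $J$ even and so large that $\Theta$ moves the points of $\bar B(z,4\alpha)$ by less than $\alpha''$. For $j\in\Z/J\Z$, set $\Phi_j=\Theta^jS$ if $j$ is even, and $\Phi_j=\Theta^j\mathsf AS$ if $j$ is odd. Finally we fix $\alpha'\le\alpha''/4$, small enough for Step 2.

The maps $y\mapsto R\Phi_j(y/R)$ preserve area. For large $R$ they satisfy the assumptions of Lemma \ref{lem.deform}, with $\delta$ replaced by a universal multiple of $\delta$. So each of them transforms the event in \eqref{eq.likely} into an event whose probability is at least as large. By a union bound, the following holds with $\P'$-probability tending to $1$ along a sequence of values of $R$. For every $j$ there are a compact set $D_j\subset\Phi_j(B^{2\alpha'})$ and a continuum $K_j\subset D_j$ such that:
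\begin{itemize}
\item $RD_j$ is pinned in $R\Phi_j(\Omega^{-2\alpha'})$ for the force $F-C\delta$;
\item $K_j$ is within Hausdorff distance $\alpha''$ of $\Phi_j(K)$.
\end{itemize}

By \eqref{eq.cross}, $K_j$ meets $K_{j+1}$ for every $j$. As $K_j\subset\bar B(\Theta^jz,5\alpha)$, this closed chain winds once around $o$. Therefore the component $G$ of $o$ in $\R^2\setminus\bigcup_jK_j$ satisfies
\[
B(o,\Lambda-5\alpha)\subset G\subset\bar B(o,\Lambda+5\alpha).
\]
In particular $G$ contains all the mouths $D_j\setminus\Phi_j(\Omega^{-2\alpha'})$. The set $D=G\cup\bigcup_jD_j$ is compact. Each of its boundary points lies in some $D_j$ and outside the mouth of that set. By \eqref{eq.union}, $RD$ is pinned in $\R^2$. Moreover $\bar B(o,\Lambda/2)\subset D\subset\bar B(o,2\Lambda)$.

We have shown that $\limsup_{r\to\infty}\P'[I_r(F-C\delta)]=1$. Lemma \ref{lem.deform}, applied to the dilation of ratio $\sqrt{1+\delta}$, gives the same statement under $\P$ with a larger $C$. By \eqref{eq.Fc}, $F-C\delta\le F_c$.
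\end{proof}

We need the same conclusion for cups which last only for a finite time $\tau$. A \emph{$\tau$-cup of size $R$} consists of a triple in $\mathcal X(\delta,\alpha)$ and a subsolution $w:R\Omega\to[0,\tau]$ which vanishes outside $RB$ and equals $\tau$ on $RK$.

\begin{Lemma}\label{lem.taucup}
The event that there is a $\tau$-cup of size $R$ decreases with $\tau$. If it holds for every $\tau$, then there is a cup of size $R$.
\end{Lemma}

\begin{proof}
The first claim follows by truncation. For the second, take $\tau_j$-cups $w_j$ with $\tau_j\to\infty$, whose triples converge to $(\Omega,B,K)$. Let $v$ be the upper half-relaxed limit of $w_j/\tau_j$ in $R\Omega$. It takes values in $[0,1]$, vanishes outside $RB$, equals $1$ on $RK$, and satisfies \eqref{eq.sub} with right-hand side $0$. So $(1-k(1-v))_+$ is a subsolution for every $k>0$, and so is the decreasing limit $\1_{\{v=1\}}$. By Lemma \ref{lem.indicator}, the closure of $\{v=1\}$ is a cup.
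\end{proof}

\subsection{Crossing a box in bounded time}

Let $m\ge0$ be a subsolution in $\R^2$ and let $\ell>0$. We say that a point $z$ is \emph{reached} at time $t$ if $\{m<t\}\cap B(z,2\ell)$ contains a path of diameter at least $\ell/2$. We say that it is \emph{cleared} at time $t$ if every point of $\bar B(z,3\ell)$ lies in a $t$-pocket of diameter less than $\ell/10$.

Suppose that $z$ is cleared at time $t$. Then no connected subset of $\{m\ge t\}$ joins two opposite sides of the square of side $\ell$ centred at $z$. By planar duality, a path in $\{m<t\}$ crosses this square. Hence
\begin{equation}\label{eq.spread}
\text{if $z$ is cleared at time $t$, then $z\pm\ell e_1$ and $z\pm\ell e_2$ are reached at time $t$.}
\end{equation}

\begin{Lemma}\label{lem.clear}
For every small $\delta>0$ there are $\alpha>0$ and an integer $J_0$ such that the following holds for all $\ell,\tau>0$ and all subsolutions $m\ge0$. If there is no $\tau$-cup of size $\ell$ and $0$ is reached at time $t$, then $0$ is cleared at time $t+J_0\tau$.
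\end{Lemma}

\begin{proof}
In this proof lengths are measured in units of $\ell$. Let $r_0=\delta/400$. We choose $\alpha\le r_0/50$ such that
\begin{equation}\label{eq.alpha}
60r\alpha+1800\alpha^2\le(\delta r/2)^2\qquad\text{for all }r\in[r_0/2,6].
\end{equation}
Let $U_s\subset\{m\ge s\}$ be the complement of the union of the $s$-pockets of diameter less than $1/10$. These sets decrease with $s$.

For $x\in U_s$, let $K_s(x)$ be the component of $x$ in the compact set $\{m\ge s\}\cap\bar B(x,\alpha)$. It meets $\partial B(x,\alpha)$. Indeed, otherwise it would lie in a relatively open and closed subset which avoids this circle, and $x$ would be in a small $s$-pocket. So $\alpha\le\diam K_s(x)\le2\alpha$. Being connected, $K_s(x)$ is contained in $U_s$.

\emph{Step 1: a small disc is cleared.} There is a path $\pi\subset\{m<t\}\cap B(0,2)$ whose endpoints are at distance $1/4$. Let $x_0$ be their midpoint. Let $\Omega_+$ and $\Omega_-$ be the two discs of radius $3/\delta$ whose boundaries pass through both endpoints. The lens $\Omega_+\cap\Omega_-$ contains $B(x_0,r_0)$ and is contained in $\bar B(x_0,1/8)$. Let $\gamma_\pm$ be the closed curve formed by $\pi$ and by the side of the lens which lies on $\partial\Omega_\pm$.

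Suppose that $x\in U_{t+\tau}\cap B(x_0,r_0/2)$. The winding numbers of $\gamma_+$ and $\gamma_-$ around $x$ differ by one. So one of them, say the first, is not zero. The component $G$ of $x$ in $\R^2\setminus\gamma_+$ is then contained in $B=\bar B(0,3)$. Since $\partial G\cap\Omega_+\subset\pi$ and $(m-t)_+$ vanishes near $\pi$, the function
\[
w=\big((m-t)_+\wedge\tau\big)\,\1_G
\]
is a subsolution in $\Omega_+$. The continuum $K_{t+\tau}(x)$ avoids $\gamma_+$, so $w=\tau$ on it. Its distance to $\R^2\setminus\Omega_+$ is at least $20\alpha$. We have produced a $\tau$-cup, which is impossible. Thus $U_{t+\tau}$ misses $B(x_0,r_0/2)$.

\emph{Step 2: the disc grows.} Suppose that $U_s$ misses $B(x_0,r)$, where $r_0/2\le r\le6$. We claim that $U_{s+\tau}$ misses $B(x_0,r+\alpha)$. Otherwise, take $x\in U_{s+\tau}$ with $r\le|x-x_0|<r+\alpha$, and set
\[
e=\frac{x-x_0}{|x-x_0|},\quad\rho=\frac r2+30\alpha,\quad\Omega=B\Big(x_0+\frac r2e,\rho\Big),\quad B=\bar B(x_0+re,\delta\rho).
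\]
If $y\in\Omega$ and $|y-x_0|\ge r$, the parallelogram identity gives
\[
|y-x_0-re|^2\le2\rho^2-r^2/2=60r\alpha+1800\alpha^2 .
\]
By \eqref{eq.alpha}, $\Omega\cap U_s\subset B$, and $B$ meets $\partial\Omega$. The function $((m-s)_+\wedge\tau)\1_{U_s}$ is a subsolution by Lemma \ref{lem.pocket}. It vanishes on $\Omega\setminus B$. It equals $\tau$ on $K_{s+\tau}(x)$, which is at distance at least $28\alpha$ from $\R^2\setminus\Omega$. This is again a $\tau$-cup, and the claim follows.

After at most $\lceil6/\alpha\rceil$ such steps, the cleared disc contains $B(x_0,6)$ and hence $\bar B(0,3)$.
\end{proof}

We now fix $\delta$ as in Theorem \ref{thm.cups}, and $\alpha,J_0$ as in Lemma \ref{lem.clear}. By Theorem \ref{thm.cups} and Lemma \ref{lem.taucup}, we can choose an integer $\ell\ge2$, and then $\tau$, so that a $\tau$-cup of size $\ell$ exists with probability at most $q_0$.

A site $z\in\ell\Z^2$ is \emph{good} if the medium translated by $-z$ has no such $\tau$-cup. This event is decreasing in $\Pi$ and depends only on the obstacles centred in $B(z,12\ell)$. So $(P_1)$ applies. By Lemma \ref{lem.clear} and \eqref{eq.spread}, with $\tau_0=J_0\tau$,
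\begin{equation}\label{eq.path}
\begin{array}{c}
\text{if the first site of a nearest neighbour path of $k$ good sites is reached}\\
\text{at time $t$, then all its sites are cleared at time $t+k\tau_0$.}
\end{array}
\end{equation}

\section{The time function}

\subsection{Preliminaries}

Let $\nu(x)$ be the largest size of a cluster having a site within distance $5\ell$ of $x$, with $\nu(x)=0$ if there is none. For large $n$, set $L=L_n=(\log n)^2$. Let $\mathcal E_n$ be the event that no cluster of size larger than $L$ meets $B(0,n^2)$. By $(P_1)$,
\begin{equation}\label{eq.En}
\P[\mathcal E_n^c]\le Cn^4e^{-2L}.
\end{equation}
In particular, almost surely $\mathcal E_n$ holds for all large $n$.

\begin{Lemma}\label{lem.lip}
For large $n$, the following holds on $\mathcal E_n$. Let $O$ be a connected open set which meets $B(0,n^2/2)$ and satisfies $\diam O\ge L^{3/2}$. Then, for $x,x'\in B(0,n^2/2)$,
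\begin{align}
|T(O,x)-T(O,x')|&\le C_1(1+\nu(x))\qquad\text{if }|x-x'|\le1,\label{eq.osc}\\
|T(O,x)-T(O,x')|&\le CL(1+|x-x'|).\label{eq.lip}
\end{align}
If moreover $O'$ is open, $O\subset O'\subset O+\bar B(0,r)$ and $\overline{O'}\subset B(0,n^2/2)$, then
\begin{equation}\label{eq.source}
0\le T(O,\cdot)-T(O',\cdot)\le CL(1+r)\qquad\text{in }B(0,n^2/2).
\end{equation}
\end{Lemma}

\begin{proof}
By $(P_2)$, $\bar B(x,1)$ is surrounded by a circuit $\Gamma$ of $k\le C(1+\nu(x))\le CL$ good sites. Let $y,y'$ be two points inside $\Gamma$, and let $t>T(O,y)$. The set $A_t$ is open and connected, and is too large to be contained in the interior of $\Gamma$.

If $A_t$ misses $\Gamma$, it lies outside $\Gamma$. The interior of $\Gamma$ is then a connected subset of $\{m_O\ge t\}$. So a $t$-pocket which contains $y$ also contains $y'$, and $T(O,y')\le t$.

If $A_t$ meets $\Gamma$, one site of $\Gamma$ is reached at time $t$. By \eqref{eq.path}, $\Gamma$ is covered by finitely many $(t+k\tau_0)$-pockets. Their union with the interior of $\Gamma$ is again such a pocket. So $T(O,y')\le t+k\tau_0$.

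Since $T(O,\cdot)=0$ on $O$, we see that $T(O,\cdot)$ is finite in $B(0,n^2/2)$ and satisfies \eqref{eq.osc}. Summing along a segment gives \eqref{eq.lip}. Then \eqref{eq.source} follows from Lemma \ref{lem.restart}.
\end{proof}

\subsection{A concentration inequality}

We write
\[
T_n(y,x)=T(B(y,L_n^2),x),\qquad N=\lceil nL^2\rceil,\qquad\mu(n)=\E\big[T_n(0,ne_1)\wedge N\big].
\]

\begin{Theorem}\label{thm.conc}
For large $n$ and all $x,y$ with $|x-y|=n$,
\[
\P\big[\,|T_n(y,x)-\mu(n)|>\sqrt n\,L^4\,\big]\le e^{-L/2}.
\]
\end{Theorem}

\begin{proof}
By invariance under rigid motions, we may take $y=0$ and $x=ne_1$. Let $O=B(0,L^2)$ and $X=T(O,x)\wedge N$. By \eqref{eq.lip}, $X=T(O,x)$ on $\mathcal E_n$.

We reveal the obstacles as the front approaches them. For $0\le k\le N$, let $S_k$ be the union of the closed unit squares of the grid $\Z^2$ which meet $A_k+B(0,2)$. By Lemma \ref{lem.basic}(a) and (b), there is a deterministic $C_2$ such that $S_{k+1}\subset S_k+B(0,C_2)$. In particular $S_k$ takes finitely many values.

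By Lemma \ref{lem.basic}(d), $m_O\wedge k$ is unchanged if $\Pi$ is modified outside $S_k$. Hence the event $\{S_k=S\}$ depends only on $\Pi\cap S$. Let $\mathcal F_0$ be trivial and, for $k\ge1$, let $\mathcal F_k$ be generated by $S_k$ and $\Pi\cap S_k$. These $\sigma$-fields increase, and $m_O\wedge k$ is $\mathcal F_k$-measurable. Given $\mathcal F_k$, the obstacles outside $S_k$ form a Poisson process with the original law.

Let $M_k=\E[X\mid\mathcal F_k]$ and $d_k=M_{k+1}-M_k$. The variable $X\wedge k$ is $\mathcal F_k$-measurable. So $M_N=X$, and $d_k=0$ on $\{X<k\}$. On $\{X\ge k\}$, identity \eqref{eq.dp} gives $X=(k+T(A_k,x))\wedge N$. We compare this with
\[
X_k=(k+T(O_k,x))\wedge N,\qquad O_k=S_k+B(0,C_2+2).
\]
Once $S_k$ is known, $X_k$ depends only on obstacles outside $S_k+B(0,C_2)$, a set which contains $S_{k+1}$. Therefore
\[
\E[X_k\mid\mathcal F_{k+1}]=\E[X_k\mid\mathcal F_k].
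\]
We have $O_k\subset B(0,CN)$ and $O_k\subset A_k+\bar B(0,C)$. So \eqref{eq.source} gives $|X-X_k|\le CL$ on $\mathcal E_n\cap\{X\ge k\}$. It follows that
\[
|d_k|\le CL+N\,\P[\mathcal E_n^c\mid\mathcal F_k]+N\,\P[\mathcal E_n^c\mid\mathcal F_{k+1}].
\]
With $h=CL+2$, Markov's inequality yields $\P[|d_k|>h]\le2N\P[\mathcal E_n^c]$. In addition $|d_k|\le N$. The martingale differences
\[
d'_k=d_k\1_{\{|d_k|\le h\}}-\E[d_k\1_{\{|d_k|\le h\}}\mid\mathcal F_k]
\]
thus satisfy $|d_k'|\le2h$ and $\E|d_k-d'_k|\le4N^2\P[\mathcal E_n^c]$. By Azuma's inequality,
\[
\P\big[|X-\mu(n)|>\sqrt n\,L^4\big]\le2\exp\Big\{-\frac{(\sqrt n\,L^4-1)^2}{8Nh^2}\Big\}+4N^3\P[\mathcal E_n^c].
\]
Since $Nh^2\le CnL^4$, the result follows from \eqref{eq.En}.
\end{proof}

\subsection{An almost subadditive quantity}

\begin{Theorem}\label{thm.speed}
There is $c\in(0,F+2]$ such that $\mu(n)/n\to1/c$. Almost surely,
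\begin{equation}\label{eq.shape}
\sup_{y\in\Z^2\cap B(0,n)}\ \sup_{x\in B(y,n)}\Big|T_n(y,x)-\frac{|x-y|}{c}\Big|=o(n)\qquad\text{as }n\to\infty .
\end{equation}
\end{Theorem}

\begin{proof}
Let $n/2\le k\le2n$, $x=ne_1$ and $x'=(n+k)e_1$. On $\mathcal E_n$, inequality \eqref{eq.lip} gives $T_n(0,\cdot)<T_n(0,x)+CL^3$ on $\bar B(x,L_k^2)$. By Lemma \ref{lem.restart},
\[
T_{n+k}(0,x')\le T_n(0,x')\le T_n(0,x)+CL^3+T_k(x,x').
\]
By Theorem \ref{thm.conc}, with positive probability $\mathcal E_n$ holds and the times $T_{n+k}(0,x')$, $T_n(0,x)$, $T_k(x,x')$ are within $C\sqrt nL^4$ of $\mu(n+k)$, $\mu(n)$, $\mu(k)$. Hence
\[
\mu(n+k)\le\mu(n)+\mu(k)+C(n+k)^{2/3}\qquad\text{for }n/2\le k\le2n .
\]
We use the following theorem of de Bruijn and Erd\H os \cite[Theorem 23]{BE}. If $a_{n+k}\le a_n+a_k+\varphi(n+k)$ for $n/2\le k\le2n$, where $\varphi$ is positive and increasing and $\sum\varphi(n)/n^2<\infty$, then $a_n/n$ has a limit in $[-\infty,\infty)$. So $\mu(n)/n$ has a finite limit.

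This limit is at least $1/(F+2)$. Indeed, a pocket containing $ne_1$ has a boundary point outside $B(0,n)$, to which we apply Lemma \ref{lem.basic}(a). This defines $c$.

For $y\in\Z^2\cap B(0,n)$ and an integer $r\in[\sqrt n,n]$, choose $\lceil2\pi r\rceil$ equally spaced points on $\partial B(y,r)$. There are polynomially many such points in all. By Theorem \ref{thm.conc} and the Borel--Cantelli lemma, almost surely $T_r(y,x)=r/c+o(n)$, uniformly over these points $x$. As $L_r\ge L_n/4$, inequality \eqref{eq.source} lets us replace $T_r$ by $T_n$. The remaining points $x$ are handled by \eqref{eq.lip}.
\end{proof}

\section{Local barriers and homogenization}

\subsection{Comparison with the flow}

\begin{Lemma}\label{lem.compare}
Let $F>0$ and let $u$ solve \eqref{eq.flow} with $\ep=1$.

(a) Let $w\ge0$ be a bounded subsolution which vanishes outside a compact set $D$. If $w(x)\ge t+1$, then $u(x,t)\le\max_Du_0$.

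(b) Let $r\ge1/F$ and $O=B(z,r)$. Assume that $f=0$ and $u_0\ge a$ on $\bar B(z,2r)$. If $m_O(x)<t$, then $u(x,t)\ge a$.
\end{Lemma}

\begin{proof}
(a) By \eqref{eq.sub}, $t-w(x)$ is a supersolution of \eqref{eq.flow}. So is
\[
\max_Du_0+2\|u_0\|_\infty\big((t+1-w(x))_+\wedge1\big).
\]
This function lies above $u$ at time $0$, and outside $D$ at all times. We conclude by comparison.

(b) Consider a smooth radially nonincreasing function which equals $a$ on $O$ and $a\wedge\inf u_0$ outside $B(z,2r)$. Since $F\ge1/r$, it is a stationary subsolution of \eqref{eq.flow}. Hence $u\ge a$ on $O$ at all times.

Fix $a'<a$ and set
\[
m(x)=\sup\{s\in[0,t]:\ u(x,s)\le a'\},\qquad\sup\emptyset=0 .
\]
This function is upper semicontinuous and vanishes on $O$. Let $\phi$ touch it from above at $x$. If $m(x)=0$, then $\phi$ has a local minimum at $x$, and \eqref{eq.sub} holds. If $m(x)>0$, then $(y,s)\mapsto s-\phi(y)$ touches the supersolution $\1_{\{u>a'\}}$ from below at $(x,m(x))$, relative to $\{s\le t\}$. The viscosity inequality, which is valid up to the final time $t$, gives \eqref{eq.sub} again. So $m\le m_O$. In particular $m_O(x)<t$ implies $u(x,t)>a'$.
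\end{proof}

\subsection{Construction of local barriers}

Theorem \ref{thm.speed} describes fronts which come from a small disc. We now show that concave fronts are not faster, by cutting off the time function. We work on an event of full probability on which \eqref{eq.shape} holds and $\mathcal E_n$ holds for all large $n$.

\begin{Lemma}\label{lem.barrier}
Let $\eta\in(0,1/4)$. There are $\Lambda,s_0>0$ such that the following holds almost surely, for every $s\in(0,s_0)$ and all $n$ large enough, depending on $s$. For every $x\in B(0,n/2)$ and every unit vector $e$, there is a bounded subsolution $w\ge0$ in $\R^2$ which satisfies $w(x)\ge(1-3\eta)sn/c$ and vanishes outside
\[
\{x':\ |x'-x|\le\Lambda sn,\ (x'-x)\cdot e\le sn\}.
\]
\end{Lemma}

\begin{proof}
We shall apply Lemma \ref{lem.cutoff} with $\beta=\eta/C_*$. In this proof constants may depend on $\eta$. Fix a smooth probability density $\zeta$ supported in $B(0,1)$.

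\emph{Step 1: the function $\omega$.} Let $M=C_1/\beta$, with $C_1$ as in \eqref{eq.osc}. For $M'\ge6\ell$ and an integer $n_0\ge2$, set $\omega=\zeta*\omega_0$, where
\[
\omega_0(x)=M\max\Big\{n_0,\ \sup_{|\mathcal C|\ge n_0}\Big(2|\mathcal C|-\frac{\dist(x,\mathcal C)}{M'}\Big)\Big\}
\]
and the supremum is over clusters $\mathcal C$. As $\mathcal E_n$ holds for all large $n$, the function $\omega_0$ is finite, and $\omega\le CL$ in $B(0,n)$ for large $n$. It is $M/M'$-Lipschitz. We fix $M'$, independently of $n_0$, so that $|D\omega|\le1$ and $|D^2\omega|\le1$. By construction
\begin{equation}\label{eq.omega}
\beta\omega\ge C_1(1+\nu).
\end{equation}

\emph{Step 2: the function $\sigma$.} Let $M''=2M'+2\ell+3$. To each cluster with $|\mathcal C|\ge n_0$ attach the closed disc of radius $M''|\mathcal C|$ centred at its first site in lexicographic order. Let $\mathcal Z$ be the union of these discs. Then $\omega=Mn_0$ within distance $1$ of $\R^2\setminus\mathcal Z$.

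Let $d(x,x')$ be the infimum, over paths from $x$ to $x'$, of the length travelled outside $\mathcal Z$. We fix $n_0$ and $\theta$ as in Lemma \ref{lem.fpp}. We apply that lemma to integer points and integer radii, and use the Borel--Cantelli lemma. Almost surely, for large $n$,
\[
d(x,x')\ge\theta|x-x'|/2\qquad\text{if }x\in B(0,n)\text{ and }|x-x'|\ge\sqrt n .
\]
The function $d(x,\cdot)$ is $1$-Lipschitz, and locally constant in the interior of $\mathcal Z$. Set $\sigma=\theta_1\,\zeta*d(x,\cdot)$. Its gradient vanishes wherever $\omega\ne Mn_0$. So the bounds on $\sigma$ in Lemma \ref{lem.cutoff} hold for a small deterministic $\theta_1\in(0,1)$. Moreover, with $\theta_2=\theta\theta_1/4$,
\begin{equation}\label{eq.sigma}
\sigma\ge0,\qquad\sigma(x)\le1,\qquad\sigma(x')\ge\theta_2|x'-x|\quad\text{if }|x'-x|\ge\sqrt n .
\end{equation}

\emph{Step 3: the barrier.} Let $\Lambda=2/(c\theta_2)$, $\Lambda'=\Lambda^2/\eta$ and $s_0=1/(4(\Lambda+\Lambda'+1))$. Let $y$ be a point of $\Z^2$ closest to $x+\Lambda'sn\,e$. With $t_1=(1-\eta)sn/c$, define the subsolution
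\[
v=\big(T_n(y,\cdot)-T_n(y,x)+t_1\big)_+\wedge t_1 .
\]
It satisfies $v(x)=t_1$. For $x'$ in $\Omega=B(x,\Lambda sn)$ we have
\[
|x'-y|-|x-y|\le-(x'-x)\cdot e+\eta sn/2+2 .
\]
By \eqref{eq.shape}, for large $n$, $v$ vanishes at the points of $\Omega$ where $(x'-x)\cdot e\ge sn$.

By \eqref{eq.osc} and \eqref{eq.omega}, Lemma \ref{lem.cutoff} applies to $v$ in $\Omega$. It gives a subsolution $w_0$ with
\[
(1-\eta)v-\sigma\le w_0\le(1-\eta)v-\sigma+C_3L .
\]
The function $w=(w_0-C_3L)_+$ vanishes wherever $v$ does. By \eqref{eq.sigma} and the choice of $\Lambda$, it also vanishes outside $B(x,\Lambda sn/2)$. So its extension by $0$ is a subsolution in $\R^2$. Finally $w(x)\ge(1-\eta)t_1-1-C_3L\ge(1-3\eta)sn/c$ for large $n$.
\end{proof}

\begin{Lemma}\label{lem.shrink}
Almost surely, the following holds for all $x_0\in\R^2$ and $0<r_1<r$. Let $O_\ep=\R^2\setminus\bar B(x_0/\ep,r/\ep)$. Then
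\[
\liminf_{\ep\to0}\ \inf_{\bar B(x_0/\ep,\,r_1/\ep)}\ep\,m_{O_\ep}\ \ge\ \frac{r-r_1}{c}.
\]
\end{Lemma}

\begin{proof}
We use Lemma \ref{lem.barrier} for all rational $\eta$. Let $n=\lceil4(|x_0|+r)/\ep\rceil$, $z=x_0/\ep$ and $m=m_{O_\ep}$. Let $h=sn$, where $s$ is fixed and so small that $\Lambda^2h\le2\eta r_1/\ep$ for small $\ep$.

Suppose that $m\ge t$ on the disc $\bar B(z,\rho+(1+\eta)h)$, where $t\ge0$, $\rho\ge r_1/\ep$, and this disc misses $O_\ep$. Let $x\in\bar B(z,\rho)$ and write $x-z=|x-z|e$. Let $w$ be the corresponding barrier. If $w(x')>0$, then
\[
|x'-z|^2\le\rho^2+2\rho h+\Lambda^2h^2\le(\rho+(1+\eta)h)^2 .
\]
So $w$ vanishes on $A_t$, and Lemma \ref{lem.basic}(b) gives $w\le(m-t)_+$. Therefore $m\ge t+(1-3\eta)h/c$ on $\bar B(z,\rho)$.

We iterate, starting from the radius $r/\ep$ and from $t=0$. This gives
\[
m\ge\frac{1-3\eta}{1+\eta}\cdot\frac{(r-r_1)/\ep-2h}{c}\qquad\text{on }\bar B(z,r_1/\ep).
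\]
We let $\ep\to0$, then $s\to0$, then $\eta\to0$.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{thm.main}(i)]
Let $F<F_c$, and choose $r\ge1$ with $\P[I_r(F)]>1-q_0$. In this proof only, a site of $r\Z^2$ is good if the corresponding translate of $I_r(F)$ holds. By $(P_1)$, $(P_2)$ and the Borel--Cantelli lemma, every $x$ is surrounded by a good circuit of length at most $Y+C\log(1+|x|)$, with $Y$ almost surely finite.

The pinned sets attached to the sites of this circuit cover the circuit. Let $D$ be their union with its interior. Then $D$ is compact, contains $x$, and is pinned in $\R^2$ by \eqref{eq.union}. By Lemma \ref{lem.indicator}, we can apply Lemma \ref{lem.compare}(a) to $w=(t+1)\1_D$. We get $u(x,t)\le\max_Du_0$, which is the claim with a larger $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}(ii)]
Let $c$ be given by Theorem \ref{thm.speed}.

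\emph{Proof of (a).} Let $x_0\in\R^2$, $t_0\ge0$ and $r>ct_0$. By Lemma \ref{lem.shrink}, $m_{O_\ep}(x/\ep)\ge t/\ep+1$ for all $(x,t)$ in a neighbourhood of $(x_0,t_0)$ and all small $\ep$. Lemma \ref{lem.compare}(a), applied to a truncation of $m_{O_\ep}$, gives $u^\ep\le\max_{\bar B(x_0,r)}u_0$ in this neighbourhood. Letting $r\downarrow ct_0$, we see that the upper half-relaxed limit of $u^\ep$ is at most $\bar u$. This is (a).

\emph{Seeds.} Let $r_*=\max\{\ell,1/F\}$. Call $z\in\ell\Z^2$ a \emph{seed} if it starts an infinite self-avoiding nearest neighbour path of good sites, and no obstacle is centred in $\bar B(z,2r_*+1)$. Both events are decreasing in $\Pi$ and have positive probability. By the Harris inequality for Poisson processes \cite{LP}, so does their intersection. By the ergodic theorem, almost surely, for every $y\in\R^2$ there are seeds $z_\ep$ with $\ep z_\ep\to y$.

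Let $z\in B(0,n)$ be a seed and let $O=B(z,r_*)$. For $m_O$, the site $z$ is reached at every positive time. By \eqref{eq.path}, $\diam A_t\ge L^{3/2}$ for $t=CL^4$. We apply \eqref{eq.lip} to $A_t$ and use \eqref{eq.dp}. This gives $T(O,\cdot)<CL^4$ on $\bar B(z,L^2)$. By Lemma \ref{lem.restart},
\[
T_n(z,\cdot)\le T(O,\cdot)\le T_n(z,\cdot)+CL^4 .
\]
Together with \eqref{eq.shape}, this shows that, if the $z_\ep$ are seeds and $\ep z_\ep\to y$, then
\begin{equation}\label{eq.seed}
\ep\,T(B(z_\ep,r_*),x/\ep)\to|x-y|/c\qquad\text{locally uniformly in }x .
\end{equation}

\emph{Proof of (b).} Suppose that (b) fails for some $t,\eta,r$. Along a sequence $\ep\to0$, there are continua $\Gamma_\ep\subset\bar B(0,r)$, with diameters bounded below, on which $u^\ep(\cdot,t)\le\bar u(\cdot,t)-\eta$. We may assume that some points $x_\ep\in\Gamma_\ep$ converge to a point $x$.

Let $a=\bar u(x,t)-\eta/2$. There are three non-collinear points $y_1,y_2,y_3\in B(x,ct)$ with $u_0(y_i)>a$. Choose $\rho>0$ so small that, on $\bar B(x,2\rho)$, we have $\bar u(\cdot,t)-\eta<a$ and $|\cdot-y_i|<ct$ for each $i$. We replace $\Gamma_\ep$ by the component of $x_\ep$ in $\Gamma_\ep\cap\bar B(x_\ep,\rho)$. If $\rho$ is small enough, its diameter is at least $\rho$. Along a subsequence, $\Gamma_\ep$ converges to a continuum $\Gamma$ which is not a point.

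Fix $i$, choose seeds with $\ep z_\ep\to y_i$, and let $O=B(z_\ep,r_*)$. Since $u^\ep(\cdot,t)<a$ on $\Gamma_\ep$, Lemma \ref{lem.compare}(b) gives $m_O\ge t/\ep$ on $\Gamma_\ep/\ep$ for small $\ep$. On the other hand, \eqref{eq.seed} gives $T(O,\cdot)<t/\ep$ on this set. For $s<t/\ep$, an $s$-pocket which meets $\Gamma_\ep/\ep$ contains it. So $T(O,\cdot)$ is constant on $\Gamma_\ep/\ep$, and by \eqref{eq.seed} the distance to $y_i$ is constant on $\Gamma$.

This holds for three non-collinear points $y_i$. Hence $\Gamma$ is a point, a contradiction.
\end{proof}

\appendix
\section{Appendix}

\subsection{Bounds on the critical force}

\begin{Lemma}\label{lem.positive}
We have $0<F_c\le\|b\|_\infty$.
\end{Lemma}

\begin{proof}
Testing a compact pinned set with an enclosing circle shows that $g<0$ at some point. This gives the upper bound.

For the lower bound, there are $f_0,r_1>0$ and a subprocess of centres, of positive intensity, within distance $r_1$ of which $f\ge f_0$. Fix a large integer $J$, and consider a regular $J$-gon inscribed in $\partial B(0,2r)$. For large $r$, with probability larger than $1-q_0$, each vertex is within distance $\sqrt r$ of such a centre. These centres form a convex polygon whose exterior angles are at most $3\pi/J$.

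We fix $r$ and let $F\le f_0/2$ be very small. Replace the sides by arcs of radius $1/F$ which bulge inwards. The exterior angles remain at most $4\pi/J$. Then round off the corners by tangent arcs of radius $2/f_0$. If $J$ was chosen large enough, these arcs lie within distance $r_1$ of the centres. The resulting $C^1$ curve has curvature $-F$ on the sides and $f_0/2$ at the corners. This is at most $f-F$ everywhere, so the curve bounds a pinned set and $I_r(F)$ holds.
\end{proof}

\subsection{A sharp threshold}

We use the influence theorem of \cite{BKKKL}. Let $X$ be a finite probability space with positive weights, and let $\mathcal A\subset X^n$. The influence of a coordinate is the probability that $\1_{\mathcal A}$ is not constant when that coordinate alone varies. The theorem states that some coordinate has influence at least $\P[\mathcal A](1-\P[\mathcal A])\log n/(Cn)$, where $C$ is universal. The argument below follows \cite{FK,BR}.

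\begin{Lemma}\label{lem.threshold}
With the notation of the proof of Theorem \ref{thm.cups}, assume that $\P[E_R(F,\alpha')]$ is bounded below along a sequence $R\to\infty$. Then $\P'[E_R(F-\delta,2\alpha')]\to1$ along this sequence.
\end{Lemma}

\begin{proof}
Cut the plane into square cells of side $h$. Move each obstacle to the centre of its cell, and round its mark up to a multiple of $h$. We fix $h$ so small that $f$ changes by at most $\delta/2$. The new medium is determined by the largest rounded mark in each cell, taken to be $0$ for an empty cell. These states are i.i.d.\ and take finitely many values. The event $E_R(F,\alpha')$ for the original medium implies the event $E=E_R(F-\delta/2,\alpha')$ for the new one. The event $E$ is increasing.

Consider the cell model on a torus of side $h\lceil30R/h\rceil$, with $n$ cells. The cells on which $E$ depends embed in this torus. Let $\mathcal A$ be the union of all translates of $E$, and let $p(l)$ be its probability at intensity $l\in[\lambda,(1+\delta)\lambda]$. By symmetry all cells have the same influence $\iota(l)$.

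Let $\pi_*>0$ be the probability of the largest possible rounded mark. If a cell is influential and empty, then adding to it an obstacle with this mark makes $\mathcal A$ occur. Hence
\[
p'(l)\ge nh^2\pi_*e^{-lh^2}\iota(l)\ge C^{-1}p(l)(1-p(l))\log n .
\]
As $p(\lambda)$ is bounded below, $p((1+\delta)\lambda)\to1$.

Split the translations into $J$ groups of diameter at most $\alpha'R$, with $J$ independent of $R$. By the Harris inequality, for one of the groups the union of the corresponding translates of $E$ has probability at least
\[
1-\big(1-p((1+\delta)\lambda)\big)^{1/J}.
\]
By translation invariance we may assume that this group contains $0$. The union is then contained in $E_R(F-\delta/2,2\alpha')$, whose cells also embed in the torus. This last event implies $E_R(F-\delta,2\alpha')$ for the original medium.
\end{proof}

\subsection{A first passage estimate}

\begin{Lemma}\label{lem.fpp}
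Let $M''$, $\mathcal Z$ and $d$ be as in the proof of Lemma \ref{lem.barrier}. If $n_0$ is large enough, depending on $M''$, there is $\theta>0$ such that
\[
\P\Big[\inf_{|x'-x|=r}d(x,x')<\theta r\Big]\le Ce^{-\theta r}\qquad\text{for all }x\in\R^2,\ r\ge1 .
\]
\end{Lemma}

\begin{proof}
Almost surely, a bounded set meets only finitely many of the discs which form $\mathcal Z$. Take a path from $x$ to $\partial B(x,r)$ whose length outside $\mathcal Z$ is less than $\theta r$. We cut it into steps.

From the current point, follow the path until it has moved by a distance $1$; if it ends before this, we stop. If this piece, with its initial time removed, meets none of the discs, we move to its endpoint and call this a \emph{short step}. Otherwise we choose a disc which it meets, move to the last point of the path in that disc, and call this a \emph{jump}. Different jumps use different clusters. Let $U$ be the number of short steps, and let $\Sigma$ be the total size of the clusters used. Then
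\begin{equation}\label{eq.word}
U\le\theta r,\qquad r\le U+1+3M''\Sigma .
\end{equation}

After each step we record a nearest site of $\ell\Z^2$, and for a jump we also record the cluster. Given the previous record, there are at most $9$ possibilities for a short step. There are at most $(CM''k)^4C_0^k$ possibilities for a jump which uses a cluster of size $k$. By $(P_1)$, the disjoint sets listed in a given sequence of records are all bad with probability at most $(e^2C_0)^{-\Sigma}$.

Choose $n_0$ such that $\sum_{k\ge n_0}(CM''k)^4e^{-k}\le1/4$. Summing over all finite sequences of records gives
\[
\sum36^{-U}e^{\Sigma}(e^2C_0)^{-\Sigma}\le\sum_{j\ge0}\Big(\frac14+\frac14\Big)^j=2 .
\]
By \eqref{eq.word}, the probability to be estimated is at most
\[
2\cdot36^{\theta r}\exp\Big\{-\frac{(1-\theta)r-1}{3M''}\Big\}.
\]
This proves the lemma for small $\theta$.
\end{proof}

\end{document}
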